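\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{{\bf 1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\newcommand{\inn}{\text{ in }}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Ornstein-Zernike equation at the critical\\ intensity of the three-dimensional Gilbert graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

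\begin{abstract}
\noindent We show that the Ornstein-Zernike equation (OZE) for the Gilbert graph in $\R^3$ has a unique integrable solution at the critical intensity, although the pair-connectedness function is not integrable there. This solution is the $L^1$-limit of the subcritical solutions, and it decays at least as fast as scaling theory predicts. We also determine the critical structure factor up to subpolynomial factors. Both results rest on bounds for derivatives of every order of the critical pair-connectedness function. We obtain these bounds from transfer operators that commute with rotations.
\end{abstract}

\begin{flushleft}
\textbf{Key words:} Ornstein-Zernike equation, Gilbert graph, critical percolation, pair-connectedness function, structure factor, transfer operator
\newline
\textbf{MSC (2020):} Primary: 60K35, 60D05; Secondary: 60G55, 82B43
\end{flushleft}

\section{Introduction}\label{secintro}

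Ornstein and Zernike \cite{OZ14} devised the direct correlation function in order to understand a fluid at its critical point. Their hypothesis was that this function remains integrable when the total correlation function ceases to be so. Fisher \cite{Fis64} later argued that at the critical point it should decay like a power, determined by the decay of the total correlations. The formalism was carried over to percolation in \cite{Con77}. The purpose of this paper is to prove the hypothesis, together with the predicted upper bound, for the basic model of continuum percolation in three dimensions.

Let $\eta$ be a stationary Poisson process on $\R^3$ with intensity $t$. The {\em Gilbert graph} joins any two points at distance at most $1$. Its percolation threshold $t_c$ is positive and finite; see \cite{MR96}. The {\em pair-connectedness function} $P_t(x)$ is the probability that $0$ and $x$ lie in the same cluster of $\eta\cup\{0,x\}$. The {\em Ornstein-Zernike equation} asks for a function $Q_t$ with
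\begin{align}\label{OZ}
P_t=Q_t+t\,Q_t\ast P_t.
\end{align}
Last and Ziesche \cite{LZ17} proved that \eqref{OZ} has a unique integrable solution for $t<t_c$, and that the mean cluster size equals $(1-t\int Q_t)^{-1}$. Their proof uses Wiener's inversion theorem. It requires $P_t$ to be integrable, which fails at $t_c$.

Theorem \ref{tOZ} shows that $Q_t$ converges in $L^1$, as $t\uparrow t_c$, to the unique integrable solution of the critical equation, and that
\begin{align*}
|Q_{t_c}(x)|\,P_{t_c}(x)\le |x|^{-6+o(1)},\quad |x|\to\infty.
\end{align*}
Theorem \ref{tS} shows that the critical structure factor $1+t_c\hat P_{t_c}(k)$ is finite for every $k\ne0$ and identifies its growth as $k\to0$. Neither result assumes that critical exponents exist.

The difficulty is that these statements depend on cancellations in the Fourier integral of a non-integrable function. Bounds on the size of $P_{t_c}$, however sharp, do not exclude oscillations that would destroy the cancellations. We therefore prove, in Theorem \ref{tsmooth}, that each derivative of $P_{t_c}$ at distance $s$ gains a factor $s^{-1+o(1)}$.

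The idea is as follows. The inside of a spherical shell can affect connections on the outside only through the way it links up the clusters crossing the shell. If there are few such clusters, the associated transfer operator has a bounded Hilbert-Schmidt norm. This operator commutes with rotations, so its singular values at angular momentum $\ell$ have multiplicity at least $2\ell+1$. They are therefore of order at most $\ell^{-1/2}$, and a product of many such operators is as smoothing as we wish. Playing multiplicities against a trace in this way is familiar from \cite{SX91} and \c{}\cite{Gow08}. Its use for percolation appears to be new.

Section \ref{secmain} contains the main results. In Sections \ref{secpath} and \ref{seccross} we show that shells are crossed by few clusters. Section \ref{secsmooth} treats the transfer operators, and in Section \ref{secFourier} we solve the OZE. A lemma on finite graphs is deferred to the Appendix.

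As far as we know, the critical equation has so far been solved only in the mean-field regime, by the lace expansion; see \cite{HS90} for lattices and \cite{HHLM,DL25} for the random connection model. The subcritical solution is studied further in \cite{JKM23}. Critical percolation on $\Z^3$ has become accessible only recently. The absence of an infinite cluster was proved in \cite{Led26,OAI26} along the lines proposed in \cite{KN24}. Feng \cite{Feng26} proved polynomial decay of the one-arm probability. Guo, Li and Zeng \cite{GLZ26} obtained hyperscaling and quasi-multiplicativity, using an estimate from a companion paper. These works concern the size of connection probabilities, and do not give derivative or Fourier estimates.

Sections \ref{secpath} and \ref{seccross} owe much to \cite{Feng26} and \cite{GLZ26}. They provide continuum versions of lattice results from these papers, with subpolynomial losses. Since the lattice results do not apply to the Gilbert graph, we give full proofs and indicate the borrowed arguments as we go. The main contribution of the present paper lies in Sections \ref{secsmooth} and \ref{secFourier}.

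\section{The critical Ornstein-Zernike equation}\label{secmain}

The function $P_t$ is radial, and we also write $P_t(s)$ for its value at distance $s$. It is continuous on $(1,\infty)$. The index $t$ is dropped from our functions when $t=t_c$. The letters $c,C$ denote positive constants that may change from line to line. For quantities depending on a scale $n\ge1$ we write $f\lea g$ if for each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that $f\le C_\varepsilon n^\varepsilon g$. We write $f\approx g$ if $f\lea g$ and $g\lea f$.

\begin{theorem}\label{tOZ}
For each $t\in[t_c/2,t_c]$ there is a unique $Q_t\in L^1$ satisfying \eqref{OZ}. The mapping $t\mapsto Q_t$ is continuous from $[t_c/2,t_c]$ to $L^1$, and for each $\varepsilon>0$,
\begin{align}\label{Qunif}
|Q_t(x)|\le C_\varepsilon(1+|x|)^{-4+\varepsilon},\quad x\in\R^3,\ t\in[t_c/2,t_c].
\end{align}
The critical solution $Q$ satisfies $t_c\int Q(x)\,dx=1$ and
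\begin{align}\label{Qcrit}
|Q(x)|\le C_\varepsilon\,\frac{|x|^{-6+\varepsilon}}{P(x)},\quad |x|\ge1.
\end{align}
\end{theorem}

\begin{theorem}\label{tS}
On $\R^3\setminus\{0\}$ the Fourier transform of the distribution $\delta_0+t_cP$ is a smooth function $S$. It is bounded away from $0$, it is bounded on $\{|k|\ge1\}$, and
\begin{align*}
S(k)\approx R^3P(R),\quad R:=1/|k|\ge1.
\end{align*}
\end{theorem}

\begin{theorem}\label{tsmooth}
For each $m\in\N$ the function $P$ is $m$ times continuously differentiable on some half-line $(s_m,\infty)$, and there
\begin{align*}
|P^{(m)}(s)|\lea s^{-m}P(s).
\end{align*}
\end{theorem}

\begin{remark}\rm
Theorem \ref{tcross} gives $cs^{-2}\le P(s)\le Cs^{-c}$. Hence Theorem \ref{tS} contains an infrared bound $S(k)\le C|k|^{-3+c}$ for $|k|\le 1$. It also shows that $P(s)=s^{-1-\vartheta+o(1)}$ if and only if $S(k)=|k|^{-2+\vartheta+o(1)}$. So the two usual definitions of the anomalous dimension $\vartheta$ agree. If $\vartheta$ exists, which we do not prove, then \eqref{Qcrit} reads $|Q(x)|\le|x|^{-5+\vartheta+o(1)}$.

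This exponent is optimal unless $\vartheta=0$. Indeed, suppose that $|Q(x)|\le C|x|^{-3-b}$ for some $b\in(2-\vartheta,4)$ with $b\ne2$. Then $1/S(k)=1-t_c\hat Q(k)=a|k|^2+O(|k|^b)$, where $a=0$ if $b<2$. This forces $\vartheta=0$.
\end{remark}

We prepare the proofs with some notation and a few standard facts. Let $B(x,r)$ be the closed ball with center $x$ and radius $r$, let $B(r):=B(0,r)$, and fix a unit vector $e$. A {\em chain} from a compact set $A$ to a compact set $D$ is a sequence $z_1,\dots,z_n$ with
\begin{align*}
\dist(z_1,A)\le1,\qquad |z_{i+1}-z_i|\le1\ \ (i<n),\qquad \dist(z_n,D)\le1.
\end{align*}
The empty sequence counts as a chain if $\dist(A,D)\le1$. We write $A\lr D$ (in $U$) if $\eta$ (respectively $\eta\cap U$) contains such a chain. Then $P_t(x)=\P(0\lr x)$. Define
\begin{align*}
\pi_t(r):=\P(0\lr\partial B(r)),\qquad w_t(r,R):=\P(B(r)\lr\partial B(R)).
\end{align*}
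A chain cannot jump over a sphere. Hence the first event depends only on $\eta\cap B(r)$, and the second only on $\eta\cap B(R)\setminus B(r)$. By independence,
\begin{align}\label{Ppi}
P_t(s)\le\pi_t(s/2)^2.
\end{align}

We use the Mecke equation and the Harris inequality; see \cite{LP17}. We also use the BK inequality \cite{vdB96,MR96}: the probability that several increasing events have disjoint finite witnesses in $\eta$ is at most the product of their probabilities.

Partition $\R^3$ into cubes of side $1/10$, called {\em cells}. With probability bounded below, all cells meeting $B(x,6)$ are occupied. So the Harris inequality gives, for $t\in[t_c/2,t_c]$,
\begin{align}\label{Harris}
\P(A\lr x)\ge c\,\P(A\lr B(x,5)).
\end{align}
In particular $P_t(s)\ge cP_t(s')$ whenever $|s-s'|\le5$. The next lemma goes back to Hammersley \cite{Ham57}.

\begin{lemma}\label{lHam}
There is a $c_0>0$ with the following property. If $j\ge2$, $n\ge10j$ and $\P(B(j)\lr B(ne,j))\le c_0(j/n)^2$, then $t<t_c$ and $\pi_t(s)\le4\cdot2^{-s/n}$ for all $s$.
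\end{lemma}
\emph{Proof:} Cover the shell $\{n-1\le|y|\le n\}$ by $C(n/j)^2$ balls $B(z,j)$ with $|z|=n$, and let $q_t:=\sum_z\P(B(j)\lr B(z,j)\inn B(n))$. Cutting a chain after its first point in the shell, we obtain from the BK inequality that $w_t(j,s)\le q_tw_t(j,s-n)$ for $s\ge2n$. If $c_0$ is small, then $q_t\le1/2$, and the bound follows. Moreover $q_{t'}<1$ for some $t'>t$, so that there is no percolation at $t'$.\qed

\bigskip
At $t=t_c$, the lemma, \eqref{Harris} and \eqref{Ppi} show that
\begin{align}\label{lower}
\P(B(j)\lr B(ne,j))\ge c(j/n)^2,\qquad P(s)\ge cs^{-2},\qquad \pi(s)\ge c/s
\end{align}
for $j\ge2$, $n\ge10j$ and $s\ge1$.

\section{Comparison with deterministic paths}\label{secpath}

In this section we extend the path comparison of Feng \cite[Theorem 2]{Feng26} from bond percolation to the Gilbert graph. For $U\subset\R^3$ let $U^-:=\{z:B(z,1)\subset U\}$.

\begin{proposition}\label{ppath}
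There is an absolute constant $\kappa\in(0,1)$ such that, for every $t>0$, every bounded open set $U$ and all nonempty compact sets $A,D,T$,
\begin{align*}
\P(A\nlr T\inn U\mid A\lr D\inn U)\le\sup_\gamma\P(A\cup\gamma\nlr T\inn U^-)^\kappa,
\end{align*}
provided the condition has positive probability. The supremum is over all deterministic chains $\gamma$ from $A$ to $D$ in $U$.
\end{proposition}
\emph{Proof:} We may assume that $\dist(A,D)>1$, and we restrict $\eta$ to $U$. In the first step we apply Feng's choice of a random path to a graph of cells.

Take as vertices the cells meeting $U$, a source $o$, and one {\em leaf} for each cell. There are three kinds of {\em potential edges}. An edge between two cells at distance at most $1$ is present if they contain adjacent points of $\eta$. The edge from a cell to $o$ is present if the cell contains a point within distance $1$ of $A$. The edge from a cell to its leaf is present if the cell contains a point within distance $1$ of $D$. Points in the same cell are adjacent. Hence $A\lr D$ if and only if $o$ is connected to a leaf.

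Now replace $o$ and each cell by a path, its {\em spine}, with one node for each of its potential edges, and attach each present edge at its own nodes. Add an extra node $v_0$ at one end of the spine of $o$. All degrees are now at most $3$. On $\{A\lr D\}$ construct a self-avoiding path $\Gamma=(v_0,v_1,\dots)$ as follows. Choose $v_{i+1}$ uniformly among those neighbours of $v_i$ from which a leaf can be reached without using $v_0,\dots,v_i$. Stop on reaching a leaf. There are at most two choices at each step.

Fix a possible value $\Gamma_0$ of $\Gamma$, and let $\Sigma$ be the set of its nodes other than the final leaf. Suppose its edges are present, and let $G'$ be the graph with these edges removed. Nodes of $\Sigma$ have degree at most $1$ in $G'$, so they are never interior nodes of a simple path in $G'$. It follows that there are two choices at $v_i$ exactly when the component of $v_i$ in $G'$ contains a leaf or a later node of $\Sigma$. Let $b$ be the number of components of $G'$ that meet $\Sigma$ and contain no leaf. Then
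\begin{align}\label{weight}
\P(\Gamma=\Gamma_0\mid\eta)=2^{b-|\Sigma|}\,\I\{\text{the edges of $\Gamma_0$ are present}\}.
\end{align}

In the second step we condition on $\Gamma=\Gamma_0$ and on $\eta\cap V$, where $V$ is the union of the cells whose spines $\Gamma_0$ visits. All these cells are occupied, their points are connected to $A$, and $\eta\cap V$ contains a chain from $A$ to $D$. Put $K:=A\cup(\eta\cap V)$. If $\dist(K,T)\le1$, then $A\lr T$. Assume the contrary. Then $A\lr T$ is equivalent to $K\lr T$ in $U\setminus V$. The indicator in \eqref{weight} depends only on $\eta\cap V$. Hence the conditional law of $\eta\setminus V$ has a density proportional to $2^b$ with respect to the Poisson law.

To compute $b$, we may delete from $G'$ the spines of the unvisited cells and use the points of $\eta\setminus V$ as vertices instead. Such a point $z$ is joined to the adjacent points of $\eta\setminus V$. It is also joined to a remaining node or leaf whose potential edge leads to the cell of $z$, if $z$ makes this edge present. Add a vertex $\tau$ joined to the points within distance $1$ of $T$. Every node of a remaining spine is connected to $\Sigma$ in $G'$, and leaves create no new connections. So $\tau$ is connected to $\Sigma$ if and only if $K\lr T$ in $U\setminus V$. The neighbours of any point lie in a bounded number of components. Therefore Lemma \ref{ltilt} gives an absolute constant $k$ such that
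\begin{align}\label{step2}
\P(A\nlr T\mid\Gamma,\eta\cap V)\le\P(K\nlr T\inn U\setminus V)^{1/k}.
\end{align}
On the right-hand side $K$ and $V$ are fixed and the Poisson process is a fresh one. To apply the lemma, we round the points to a fine grid and let the mesh tend to zero. Almost surely the graph eventually does not change, and $2^b$ is bounded.

In the last step we remove the restriction to the complement of $V$. Let $K^+:=\{z:\dist(z,K)\le1\}$, which contains $V$. Let $\mathcal C$ be the set of points of the fresh process in $U^-\setminus K^+$ that are connected to $T$ within $U^-\setminus K^+$. Let $Z$ be the set of all $z\in K^+$ with $\dist(z,\mathcal C\cup T)\le1$. Writing $\lambda$ for Lebesgue measure, we have
\begin{align*}
\P(K\nlr T\inn U^-)=\E e^{-t\lambda(Z\cap U^-)},\qquad
\P(K\nlr T\inn U\setminus V)\le\E e^{-t\lambda(Z\cap U\setminus V)}.
\end{align*}
Suppose that $z\in Z\cap U^-\cap V$. There are $z'\in\mathcal C\cup T$ and $x\in K$ with $|z-z'|\le1$ and $|z-x|\le1/5$. Consider the ball of radius $1/10$ around the midpoint of $z'$ and $x$. It lies within distance $7/10$ of each of $z,z',x$, and thus in $Z\cap U$. Since $\dist(z',K)>1$, it has distance more than $1/5$ from $K$, and thus misses $V$. Summing over the cells that meet $Z\cap U^-\cap V$, we obtain $\lambda(Z\cap U^-)\le C\lambda(Z\cap U\setminus V)$ with an absolute constant $C\ge 1$. By Jensen's inequality the right-hand side of \eqref{step2} is at most $\P(K\nlr T\inn U^-)^{1/(Ck)}$. This proves the result.\qed

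\begin{corollary}\label{cpath}
Let $A,D,T,K$ be nonempty compact sets. Assume that every chain from $A$ to $D$ has a subset $\Lambda\subset K$ with $\P(\Lambda\lr T)\ge p$. Then $\P(A\lr T)\ge\kappa p\,\P(A\lr D)$.
\end{corollary}
\emph{Proof:} Let $U$ be a ball increasing to $\R^3$, and use $1-(1-p)^\kappa\ge\kappa p$. The probability $\P(\Lambda\lr T\inn U^-)$ converges uniformly in $\Lambda\subset K$, because only finitely many points of $\eta$ lie within distance $1$ of $K\cup T$.\qed

\section{Crossing probabilities}\label{seccross}

In this section $t=t_c$, except in Lemma \ref{lF} and its proof. Our aim is the following result. For bond percolation on $\Z^3$, a version without subpolynomial losses is \cite[Theorem 1.1]{GLZ26}.

\begin{theorem}\label{tcross}
We have $P(s)\approx\pi(s)^2$ and $\sup_{r\le s}r\pi(r)\lea s\pi(s)$. Moreover, there is an $\alpha>0$ such that $\pi(s)\le Cs^{-\alpha}$ and, for each $\varepsilon>0$,
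\begin{align}\label{cross}
w(r,R)\le C_\varepsilon r^\varepsilon(r/R)^\alpha,\quad 1\le r\le R.
\end{align}
\end{theorem}

For $n\ge1$ we define
\begin{align*}
\Pi(n):=\sup_{s\le n}(1\vee s)\pi(s),\quad
\Psi(n):=\sup_{s\le n}(1\vee s)^2P(s),\quad
\Phi(n):=\int_0^n(1+s)P(s)\,ds.
\end{align*}
The monotonicity of $\pi$ and \eqref{Ppi} imply that
\begin{align}\label{trivial}
\Pi(an)\le a\Pi(n)\quad(a\ge1),\qquad \Psi(n)\le4\Pi(n)^2.
\end{align}

Let $\Lambda$ be a finite set whose points have mutual distances at least $1$. Let $X(\Lambda)$ be the largest number of points of $\Lambda$ adjacent to a single cluster of $\eta$. The following lemma uses the tree splitting argument of Hutchcroft \cite{Hut21}.

\begin{lemma}\label{ltree}
Let $\mu\ge1$ satisfy $\P(X(\Lambda)\ge\mu)\le1/2$, and let $l\in\N$. Then $\P(X(\Lambda)\ge54l\mu)\le2^{-l}$, and
\begin{align}\label{hit}
\sum_{a\in\Lambda}P(y-a)\le Cl\mu\,\P(y\lr\Lambda)+|\Lambda|2^{-l},\quad y\in\R^3.
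\end{align}
\end{lemma}
\emph{Proof:} A unit ball contains at most $27$ points with mutual distances at least $1$. Take a finite connected subset of $\eta$ adjacent to at least $54l\mu$ points of $\Lambda$, and assign each of these to an adjacent vertex. Each vertex receives at most $27$. The Euclidean minimal spanning tree of the subset consists of edges of the Gilbert graph. It has degrees at most $27$, because its angles are at least $60^\circ$.

Root this tree and repeatedly cut off a minimal branch carrying at least $\mu$ assigned points. Such a branch carries at most $54\mu$ of them. We obtain $l$ disjoint witnesses of $\{X(\Lambda)\ge\mu\}$, and the BK inequality gives the first claim. Since $y$ is adjacent to at most $27$ clusters, at most $27(X(\Lambda)+1)$ points $a\in\Lambda$ satisfy $y\lr a$. Taking expectations gives \eqref{hit}.\qed

\begin{lemma}\label{lstring}
Let $\Lambda=\{x_1,\dots,x_m\}$, where $m\le n$ and $|i-i'|\le|x_i-x_{i'}|\le4n$ for all $i,i'$. Then $\P(X(\Lambda)\ge\mu)\le1/2$ for some $\mu\lea\sqrt{\Psi(4n)}$, uniformly in $\Lambda$.
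\end{lemma}
\emph{Proof:} Fix $\varepsilon>0$ and put $h:=\lceil n^\varepsilon\rceil$, $l:=\lceil\log^2n\rceil$ and $\Psi:=\Psi(4n)$. We may assume that $h2^{-l}\le1/4$. Define
\begin{align*}
\mu_0:=2,\qquad \mu_{i+1}:=324\,l\mu_i+4h\sqrt\Psi.
\end{align*}
We claim that $\P(X\ge\mu_i)\le1/2$ for each block of at most $h^i$ consecutive points of $\Lambda$. The case $i=\lceil1/\varepsilon\rceil$ then proves the lemma.

The claim is trivial for $i=0$. Split a block of length at most $h^{i+1}$ into at most $h$ blocks of length $h^i$, the last one possibly shorter. By induction and Lemma \ref{ltree}, with probability at least $3/4$ all of them have $X<54l\mu_i$. Suppose that this happens and that some cluster is adjacent to $X\ge\mu_{i+1}$ points of the large block. Then there are at least $X(X-162l\mu_i)\ge\mu_{i+1}^2/2$ connected ordered pairs whose indices differ by more than $h^i$. The expected number of such pairs is at most $h^{2i+2}\Psi h^{-2i}=h^2\Psi$. By Markov's inequality this case has probability at most $1/8$.\qed

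\begin{lemma}\label{lglue}
Let $j\ge10$ and $y\in\R^3$. Assume that every chain from $A$ to $D$ contains a point at distance at most $j+1$ from $y$ and a point at distance at least $2j-1$ from $y$. Then, with $j$ as the scale,
\begin{align*}
\P(A\lr y)\gea g(j)\,\P(A\lr D),\qquad g(j):=\frac1{\sqrt{\Psi(4j)}}\int_j^{2j}P(s)\,ds.
\end{align*}
\end{lemma}
\emph{Proof:} For each integer $i$ with $[2i,2i+1]\subset[j+1,2j-1]$, the chain has a point $x_i$ with $|x_i-y|\in[2i,2i+1]$. These points form a set $\Lambda$ as in Lemma \ref{lstring}, with $n=j$. By \eqref{Harris}, $\sum_iP(y-x_i)\ge c\int_j^{2j}P(s)\,ds$. Apply \eqref{hit} with $l=\lceil\log^2j\rceil$. For large $j$ the last term is negligible by \eqref{lower}, and we obtain $\P(y\lr\Lambda)\gea g(j)$. For bounded $j$ this is trivial. Now use Corollary \ref{cpath}.\qed

\begin{lemma}\label{lhyper}
We have $s^2P(s)\approx s^2\pi(s)^2\approx\Pi(s)^2$. Moreover, with $r$ as the scale, $w(r,R)\lea\pi(R)/\pi(r)$ for $r\ge10$ and $R\ge2r$.
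\end{lemma}
\emph{Proof:} Let $j\ge10$, let $\rho$ minimize $P$ on $[j,4j]$, and take points with $|x-y|=\rho$. If $\rho\ge2j$, apply Lemma \ref{lglue} with $A=\{x\}$ and $D=B(y,j)$. Here $\P(A\lr D)\ge c\pi(4j)$, since boundedly many rotations of $D$ about $x$ cover $\partial B(x,\rho)$. If $\rho<2j$, apply the lemma at scale $2j$ with $A=\{x\}$ and $D=\partial B(y,4j)$. Here $\P(A\lr D)\ge\pi(6j)$. In both cases
\begin{align*}
P(\rho)\gea\frac{jP(\rho)}{\sqrt{\Psi(8j)}}\,\pi(6j).
\end{align*}
We cancel $P(\rho)$ and take the supremum over $j\le n/6$. This gives
\begin{align}\label{I}
\Pi(n)^2\lea\Psi(2n).
\end{align}

Next we pass from a supremum to an average. Let $\Lambda$ be a maximal subset of $\partial B(s)$ with mutual distances at least $1$, so that $cs^2\le|\Lambda|\le Cs^2$. At most $C(1+u)$ points of $\Lambda$ lie at a distance in $[u,u+1]$ from a given one. By \eqref{Harris},
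\begin{align*}
\E X(\Lambda)^2\le\sum_{a,a'\in\Lambda}P(a-a')\le Cs^2\Phi(2s).
\end{align*}
So \eqref{hit} applies with $\mu=Cs\sqrt{\Phi(2s)}$ and $y=0$. With $l=\lceil\log^2s\rceil$ it gives $s^2P(s)\lea s\pi(s)\sqrt{\Phi(2s)}$. Hence $\Psi(n)\lea\Pi(n)\sqrt{\Phi(2n)}$. Together with \eqref{I} and \eqref{trivial} this shows that $\Phi(4n)\gea\Pi(n)^2$.

For large $n$ there is therefore a power of two $j\in[16,4n]$ such that $j\int_j^{2j}P(s)\,ds\gea\Pi(n)^2$, where $n$ is the scale. By \eqref{trivial}, $g(j)\gea\Pi(n)/j$. Now let $|x-y|=s:=40n$. Two applications of Lemma \ref{lglue}, followed by \eqref{lower}, yield
\begin{align*}
P(s)\gea g(j)\,\P(y\lr B(x,j))\gea g(j)^2\,\P(B(y,j)\lr B(x,j))\gea\Pi(s)^2/s^2.
\end{align*}
In view of \eqref{Ppi} and \eqref{trivial}, this proves the first assertion. That assertion implies $g(r)\gea\pi(r)$ for all $r\ge10$. The second one now follows from Lemma \ref{lglue} with $A=\partial B(R)$, $D=B(r)$ and $y=0$.\qed

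\bigskip
It remains to show that $\pi$ decays on every range of scales. For $r\ge20$ define
\begin{align*}
F_t(r):=\sup\P\big(\gamma\nlr B(y,r/4)\inn B(3r)\big),
\end{align*}
where the supremum is over all $y$ with $|y|=r/2$ and all chains $\gamma$ from $0$ to $\partial B(r)$ in $B(r)$. The next lemma replaces the renormalization of \cite{KN24,Feng26}.

\begin{lemma}\label{lF}
There is an $\varepsilon_0>0$ such that $F_{t_c}(r)\ge\varepsilon_0$ for all $r\ge20$.
\end{lemma}
\emph{Proof:} Let $t>0$, $M\ge40$ and $R:=Mr$. Take $\gamma$ and $y$ as in the definition of $F_t(R)$, and let $s\in[3R/8,5R/8]$. Choose points $u_0,\dots,u_m\in\partial B(s)$, with $m\le21M$, such that $\dist(u_0,\gamma)\le1$, $|u_{i+1}-u_i|\le r/10$ and $u_m=sy/|y|$. Put $D_i:=B(u_i,r)$ and $U:=\{z:||z|-s|<5r\}$. Then $\gamma\lr D_0$ surely, and $D_m\subset B(y,R/4)$.

Let $\gamma'$ be a chain from $\gamma$ to $D_i$. The set $\gamma\cup\gamma'$ is connected, has diameter at least $2r$, and contains a point $z$ within distance $1$ of $D_i$. Hence it contains a chain from $z$ to $\partial B(z,r)$ in $B(z,r)$. Moving from $z$ towards $u_{i+1}$, we find a point $y'$ with $|y'-z|=r/2$ and $B(y',r/4)\subset D_{i+1}$. Also $B(z,3r)\subset U^-$. Proposition \ref{ppath} therefore gives
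\begin{align*}
\P(\gamma\lr D_i\inn U,\ \gamma\nlr D_{i+1}\inn U)\le F_t(r)^\kappa.
\end{align*}
Thus $\P(\gamma\nlr B(y,R/4)\inn U)\le21MF_t(r)^\kappa$. We can choose $\lfloor M/40\rfloor$ values of $s$ for which the shells $U$ are disjoint. By independence,
\begin{align*}
F_t(Mr)\le\big(21MF_t(r)^\kappa\big)^{\lfloor M/40\rfloor}.
\end{align*}
Fix an integer $M$ with $\kappa\lfloor M/40\rfloor\ge2$. Then there is an absolute constant $\varepsilon_0\in(0,1)$ such that $F_t(r)\le\varepsilon_0$ implies $F_t(M^ir)\le2^{-i}\varepsilon_0$ for all $i$.

Now let $s\ge2r$. Stop a chain from $0$ to $\partial B(s)$ at its first point $z$ with $|z|\ge s-1$. Together with $0$ it contains a chain from $z$ to $\partial B(z,r)$ in $B(z,r)$. The ball of radius $r/4$ around $z+rz/(2|z|)$ does not meet the interior of $B(s+r/5)$. So Proposition \ref{ppath} gives $\pi_t(s+r/5)\ge(1-F_t(r)^\kappa)\pi_t(s)$. Applying this $10M$ times at each of the scales $M^ir$, we see that $F_t(r)\le\varepsilon_0$ implies $\lim_{s\to\infty}\pi_t(s)>0$, and hence $t\ge t_c$. Finally, $F_t(r)$ is continuous in $t$, because all events in its definition depend only on $\eta\cap B(3r)$. So $F_{t_c}(r)<\varepsilon_0$ is impossible.\qed

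\bigskip
\emph{Proof of Theorem \ref{tcross}:} Put $\bar\pi(s):=s^{-1}\int_0^s\pi(u)\,du$. We show that
\begin{align}\label{decay}
\pi(s)\le(1-\alpha)\bar\pi(s),\quad s\ge120,
\end{align}
for some $\alpha>0$. The argument follows \cite[Lemma 3.2]{GLZ26}, which uses the symmetrization of \cite[Lemma 6]{Feng26}.

Let $r:=s/6$. By Lemma \ref{lF} there are $\gamma$ and $y$ such that the decreasing event $H:=\{\gamma\nlr B(y,r/4)\inn B(3r)\}$ has probability at least $\varepsilon_0/2$. For $1\le i\le n:=\lfloor r/2\rfloor-1$ choose $x_i\in\gamma$ with $|x_i|\in[2i,2i+1]$. Put $E_i:=\{x_i\lr\partial B(x_i,s)\}$ and $Y:=\sum_i\I_{E_i}$.

For a decreasing event $H'$ let $\Delta_i(H'):=\P(H')-\P(H'\mid E_i)$. This is nonnegative by the Harris inequality. By inclusion-exclusion it follows that $\Delta_i(H'\cap H'')\le\Delta_i(H')+\Delta_i(H'')$. Since $|x_i-y|\le3r/2$, a bounded number $m$ of rotations of $B(y,r/4)$ about $x_i$ cover the sphere $\partial B(x_i,|x_i-y|)$. Let $H_1,\dots,H_m$ be the corresponding rotations of $H$. Their intersection is disjoint from $E_i$, and $E_i$ is invariant under the rotations. Hence
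\begin{align*}
\P(H)^m\le\P(H_1\cap\dots\cap H_m)=\Delta_i(H_1\cap\dots\cap H_m)\le m\Delta_i(H).
\end{align*}
Summing over $i$ gives $-\operatorname{Cov}(\I_H,Y)\ge c\,\E Y$. Therefore $\operatorname{Var}Y\ge cs^2\pi(s)^2$.

For the upper bound put $u:=|i-i'|/2$, so that $|x_i-x_{i'}|\ge2u$. By independence $\P(E_i\cap E_{i'})\le\pi(u)^2$. For a second bound, take self-avoiding chains witnessing the two events. If they meet, let $z$ be the first point of the first chain that lies on the second. If $|z-x_i|\ge u$, the part of the first chain before $z$ is disjoint from the second chain. Otherwise $|z-x_{i'}|\ge u$. Then the part of the second chain before $z$ is disjoint from a chain that runs from $x_i$ through $z$ to $\partial B(x_i,4r)$. The BK inequality, applied to the three cases, gives
\begin{align*}
\P(E_i\cap E_{i'})\le3\pi(u)\pi(4r)\le5\pi(u)\bar\pi(s).
\end{align*}
Use the first bound if $\pi(u)\le2\pi(s)$, and the second one otherwise. This yields
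\begin{align*}
\operatorname{Cov}(\I_{E_i},\I_{E_{i'}})\le10\,\bar\pi(s)(\pi(u)-\pi(s)).
\end{align*}
Summing, we obtain $\operatorname{Var}Y\le Cs^2\bar\pi(s)(\bar\pi(s)-\pi(s))$. Comparison with the lower bound proves \eqref{decay}.

Since $s\bar\pi(s)$ has derivative $\pi(s)$, \eqref{decay} implies that $\pi(R)\le\bar\pi(R)\le C(r/R)^\alpha\bar\pi(r)$ for $1\le r\le R$. By Lemma \ref{lhyper}, $r\bar\pi(r)\le1+\Pi(r)\log r\lea r\pi(r)$. All assertions now follow from that lemma.\qed

\section{Smoothness of the pair-connectedness function}\label{secsmooth}

In this section we prove the following estimate, which is uniform in the intensity.

\begin{proposition}\label{psmooth}
Let $m\in\N$ and $\delta\in(0,1)$. There are constants $s_0$ and $C$ such that, for every $t\le t_c$, the function $P_t$ is $m$ times continuously differentiable on $(s_0,\infty)$, with
\begin{align*}
|P_t^{(m)}(s)|\le Cs^{-(1-\delta)m}\,\pi_t(s^{1-\delta})^2.
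\end{align*}
\end{proposition}

Call a cluster of $\eta\cap B(R)\setminus B(r)$ {\em crossing} if it contains a chain from $B(r)$ to $\partial B(R)$. We need a factorial bound for the number of such clusters. The use of thin shells in the next proof is due to Aizenman \cite{Aiz97}.

\begin{lemma}\label{lN}
Let $\beta>0$, and let $N$ be the number of crossing clusters for $R=r^{1+\beta}$. Then $\E(N+1)!\le3$ for all $t\le t_c$ and all sufficiently large $r$.
\end{lemma}
\emph{Proof:} We have $\E(N+1)!\le1+\sum_{n\ge1}(2n)^n\P(N\ge n)$. Also $N\le Cr^2$, since points of different clusters are more than $1$ apart. By \eqref{cross} and the BK inequality, $\P(N\ge n)\le r^{-an}$ for some $a\in(0,1)$ and all large $r$. So the terms with $n\le r^a/4$ add up to at most $1$.

Let $n>r^a/4$, and put $u:=r^{1-a/3}$ and $v:=r^{1-a/4}$. By \eqref{cross}, $w_t(u,v)\le1/8$ for large $r$. A sphere $\partial B(s)$ with $r\le s\le2r$ is covered by $Cr^{2a/3}\le n$ balls $B(z,u)$ centered on it. Each crossing cluster contains a chain from one of these balls to the corresponding sphere $\partial B(z,v)$. By the BK inequality, $n$ disjoint chains of this kind exist with probability at most $4^n8^{-n}=2^{-n}$. This event depends only on the points within distance $v$ of $\partial B(s)$. Using $r/(4v)$ well separated values of $s$, we obtain
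\begin{align*}
\P(N\ge n)\le2^{-nr^{a/4}/4}.
\end{align*}
Since $2n\le Cr^2$ in all nonzero terms, the remaining sum tends to $0$ as $r\to\infty$.\qed

\bigskip
\emph{Proof of Proposition \ref{psmooth}:} Put $J:=4m+5$ and choose $\beta>0$ with $(1+\beta)^J(1-\delta)<1$. Fix a large $s$ and define
\begin{align*}
\rho:=s^{1-\delta},\qquad r_0:=2\rho,\qquad r_j:=r_{j-1}^{1+\beta},\qquad y:=(s^2-\rho^2)^{1/2}e.
\end{align*}
Then $|y|-r_J\ge\rho$. Let $x$ be any point with $|x|=\rho$. For $1\le j\le J$ let $\eta_j:=\eta\cap B(r_j)\setminus B(r_{j-1})$, and let $\mathcal K_j$ be the set of crossing clusters of $\eta_j$. Connectivity in $(\eta\cap B(r_j))\cup\{x\}$ induces a partition $p_j$ of $\mathcal K_j\cup\{\ast\}$, where the symbol $\ast$ stands for $x$.

Consider the points of $\eta_j$ within distance $1$ of $\partial B(r_j)$. A cluster of $\eta_j$ containing such a point is either crossing or has no neighbour in $B(r_{j-1})$. Hence $(\eta_j,p_j)$ determines which of these points are connected to each other, and to $x$, inside $B(r_j)$. It follows that
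\begin{align*}
p_{j+1}=\phi_j(\eta_j,p_j,\eta_{j+1}),
\end{align*}
where the rule $\phi_j$ makes sense for every partition, does not involve $x$, and commutes with rotations. In the same way $\{x\lr y\}$ is determined by $(\eta_J,p_J)$ and $\eta\setminus B(r_J)$.

Let $\nu_j$ be the measure on pairs $(\omega,p)$ under which $\omega$ has the law of $\eta_j$ and $p$ is given counting measure on the partitions of $\mathcal K_j(\omega)\cup\{\ast\}$. A set of $n+1$ elements has at most $(n+1)!$ partitions. By Lemma \ref{lN}, the total mass of $\nu_j$ is therefore at most $3$. Let $\mathcal H_j:=L^2(\nu_j)$, and define $M_j\colon\mathcal H_{j+1}\to\mathcal H_j$ by
\begin{align*}
(M_jf)(\omega,p):=\E f\big(\eta_{j+1},\phi_j(\omega,p,\eta_{j+1})\big).
\end{align*}
The kernel of $M_j$ is the indicator of $\{p'=\phi_j(\omega,p,\omega')\}$. For each $(\omega,p,\omega')$ exactly one partition $p'$ contributes. So the squared Hilbert-Schmidt norm of $M_j$ equals the total mass of $\nu_j$, and
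\begin{align}\label{HS}
\|M_j\|_{\rm HS}^2\le3.
\end{align}

Let $a_x(\omega,p)$ be the conditional probability, given $\eta_1=\omega$, that $p_1=p$ and $\{\ast\}$ is not a block of $p_1$. Let $b_y(\omega,p)$ be the probability that $\eta\setminus B(r_J)$ connects $y$ to $\ast$ when the state of the last shell is $(\omega,p)$. These two events require $x\lr\partial B(x,\rho)$ and $y\lr\partial B(y,\rho)$, respectively, and the two balls lie outside the shells. Hence
\begin{align}\label{ab}
\|a_x\|\le\sqrt3\,\pi_t(\rho),\qquad\|b_y\|\le\sqrt3\,\pi_t(\rho).
\end{align}
Since the shells are independent,
\begin{align}\label{transfer}
P_t(x-y)=\langle a_x,M_1\cdots M_{J-1}b_y\rangle.
\end{align}

The group $SO(3)$ acts on each $\mathcal H_j$ by unitary operators $U_g$. They commute with the $M_j$, and $a_{gx}=U_ga_x$. Let $\mathcal H_j^\ell$ be the isotypic component of the irreducible representation of dimension $2\ell+1$. The operator $M_j$ maps $\mathcal H_{j+1}^\ell$ into $\mathcal H_j^\ell$. Each eigenspace of $M_j^*M_j$ in $\mathcal H_{j+1}^\ell$ is invariant under rotations, so its dimension is at least $2\ell+1$. By \eqref{HS},
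\begin{align}\label{mult}
\|M_j|_{\mathcal H_{j+1}^\ell}\|^2\le\frac3{2\ell+1}.
\end{align}

Define a continuous function $f$ on $[-1,1]$ by
\begin{align*}
f(v):=P_t\big((\rho^2+|y|^2-2\rho|y|v)^{1/2}\big),
\end{align*}
and let $\sum_\ell c_\ell L_\ell$ be its expansion in Legendre polynomials. Take $x=\rho e$. Then $f(\langle ge,e\rangle)=P_t(gx-y)$. Writing $dg$ for the Haar probability measure, we obtain from \eqref{transfer} that
\begin{align*}
c_\ell=\Big\langle(2\ell+1)\int L_\ell(\langle ge,e\rangle)\,U_ga_x\,dg,\ M_1\cdots M_{J-1}b_y\Big\rangle.
\end{align*}
The function $g\mapsto L_\ell(\langle ge,e\rangle)$ is a diagonal matrix coefficient of the $\ell$-th representation. By Schur's orthogonality relations, the first argument is therefore an orthogonal projection of $a_x$ onto a subspace of $\mathcal H_1^\ell$. Now \eqref{ab} and \eqref{mult} give
\begin{align*}
|c_\ell|\le C\pi_t(\rho)^2(2\ell+1)^{-(J-1)/2}=C\pi_t(\rho)^2(2\ell+1)^{-2m-2}.
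\end{align*}

By Markov's inequality for polynomials, $|L_\ell^{(i)}|\le\ell^{2i}$ on $[-1,1]$. So $f$ is $m$ times continuously differentiable, with all derivatives up to order $m$ bounded by $C\pi_t(\rho)^2$. For $s'$ near $s$ we have $P_t(s')=f(v(s'))$, where $v(s'):=(s^2-s'^2)/(2\rho|y|)$. Since $|v'(s)|\le C/\rho$ and $|v''(s)|\le C/\rho^2$, the chain rule concludes the proof.\qed

\bigskip
\emph{Proof of Theorem \ref{tsmooth}:} By Theorem \ref{tcross}, $\pi(s^{1-\delta})^2\lea s^{2\delta}P(s)$. Apply Proposition \ref{psmooth} with $\delta=1/2$ to fix $s_m$, and then with arbitrarily small $\delta$.\qed

\section{The structure factor and the solution of the OZE}\label{secFourier}

In this section $t\in[t_c/2,t_c]$, and all constants are uniform in $t$. Define
\begin{align*}
\chi_t(R):=\sup_{1\le r\le R}r^3\pi_t(r)^2,\quad R\ge1.
\end{align*}
This function is increasing, and $\chi_t(aR)\le a^3\chi_t(R)$ for $a\ge1$. By Theorem \ref{tcross},
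\begin{align}\label{chicrit}
\chi(R)\approx R^3P(R).
\end{align}

Let $\xi_t$ be the smallest integer $r\ge10$ with $r\pi_t(r)\le c_1$, or $\infty$ if there is none. If the constant $c_1$ is small enough, then \eqref{Ppi} and \eqref{Harris} show that Lemma \ref{lHam} applies with $j=2$ and $n=2\xi_t$. Hence $\xi_{t_c}=\infty$, and
\begin{align}\label{xi}
P_t(s)\le Ce^{-cs/\xi_t},\qquad \chi_t(r)\ge cr\quad(1\le r\le\xi_t).
\end{align}

Take a smooth dyadic partition of unity $(\psi_j)_{j\ge0}$ on $\R^3$, with $\psi_j$ supported in $\{2^{j-1}\le|x|\le2^{j+1}\}$ for $j\ge1$. Put $P_{t,j}:=\psi_jP_t$. For every multi-index $\beta$, \eqref{Ppi} gives
\begin{align}\label{F1}
|\partial^\beta\hat P_{t,j}(k)|\le C2^{j|\beta|}\chi_t(2^j).
\end{align}
Proposition \ref{psmooth} and integration by parts give, for $m\in\N$, $\delta\in(0,1)$ and $j\ge j_0(m,\delta)$,
\begin{align}\label{F2}
|\partial^\beta\hat P_{t,j}(k)|\le C2^{j(3+|\beta|)}\big(2^{j(1-\delta)}|k|\big)^{-m}.
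\end{align}
Hence the series $\hat P_t:=\sum_j\hat P_{t,j}$ converges, with all its derivatives, locally uniformly on $\R^3\setminus\{0\}$. There it represents the Fourier transform of $P_t$. We put $S_t:=1+t\hat P_t$.

On $\{|k|\ge1/2\}$ each derivative of $\hat P_t$ is bounded in $L^2$ and in $L^\infty$. This follows from \eqref{F2} for large $j$, and from the boundedness and compact support of $P_{t,j}$ for small $j$.

The probability $P_t(x)$ is continuous in $t$, since restricting the connection to $B(n)$ changes it by at most $\pi(n)$. By the bounds above, $\hat P_t$ is continuous in $t$, both pointwise on $\R^3\setminus\{0\}$ and in $L^2(\{|k|\ge1/2\})$.

\begin{proposition}\label{pS}
We have $S_t(k)\ge c$ for all $k\ne0$. Let $R:=1/|k|\ge1$ and $\rho:=\min\{R,\xi_t\}$. Then, with $R$ as the scale and for every multi-index $\beta$,
\begin{align}\label{Sbounds}
S_t(k)\gea\chi_t(R),\qquad|\partial^\beta S_t(k)|\lea\rho^{|\beta|}\chi_t(\rho).
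\end{align}
\end{proposition}
\emph{Proof:} For the lower bounds we may assume, by continuity, that $t<t_c$. Let $\mathcal C$ be the cluster of $0$ in $\eta\cup\{0\}$. The Palm formulas in \cite[Section 2]{LZ17} show that
\begin{align*}
S_t(k)=\E\bigg[\frac1{|\mathcal C|}\Big|\sum_{x\in\mathcal C}e^{\mathbf ik\cdot x}\Big|^2\bigg].
\end{align*}
Therefore $S_t(k)\ge\P(|\mathcal C|=1)\ge c$, and
\begin{align}\label{Slow}
S_t(k)\ge(\cos1)^2\,\E\big[|\mathcal C|\,\I\{\mathcal C\subset B(R)\}\big].
\end{align}

We bound the last expectation by a counting argument as in \cite{BCKS99}. Let $\mathcal C_r$ be the cluster of $0$ in $(\eta\cap B(r))\cup\{0\}$. Let $N$ be the number of clusters of $\eta\cap B(3r)$ that meet $B(r)$ and come within distance $1$ of $\partial B(3r)$. Cover $B(r)$ by $Cr^{3\varepsilon}$ balls of radius $r^{1-\varepsilon}$. For large $r$ we have $w_t(r^{1-\varepsilon},r)\le1/2$ by \eqref{cross}. So the BK inequality gives $\E N\le Cr^{3\varepsilon}$.

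Let $X$ be the number of points $z\in\eta\cap B(r)$ with $z\lr\partial B(z,4r)$. Each of them lies in one of these $N$ clusters. By the Mecke equation and the Cauchy-Schwarz inequality,
\begin{align*}
\big(cr^3\pi_t(4r)\big)^2\le(\E X)^2\le\E N\cdot Cr^3\,\E|\mathcal C_{4r}|.
\end{align*}
Thus $\E|\mathcal C_r|\gea r^3\pi_t(r)^2$.

Let $r\le R^{1-\varepsilon}$, with $R$ large. The event $\{B(r)\nlr\partial B(R)\}$ has probability at least $1/2$, is independent of $\mathcal C_r$, and implies $\mathcal C\subset B(R)$. So \eqref{Slow} gives $S_t(k)\gea\chi_t(R^{1-\varepsilon})\ge R^{-3\varepsilon}\chi_t(R)$. As $\varepsilon$ is arbitrary, this is the first bound in \eqref{Sbounds}.

For the second bound fix $\varepsilon>0$. By \eqref{F1}, the indices $j$ with $2^j\le\rho R^\varepsilon$ contribute at most
\begin{align*}
C\log(2R)\,R^{(3+|\beta|)\varepsilon}\rho^{|\beta|}\chi_t(\rho).
\end{align*}
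The other indices contribute a bounded amount. If $\rho=R$, this follows from \eqref{F2} with $1-\delta>1/(1+\varepsilon)$ and $m$ large. If $\rho=\xi_t<R$, it follows from \eqref{xi}, because then $2^j\le(2^j/\xi_t)^{1+1/\varepsilon}$.\qed

\bigskip
\emph{Proof of Theorem \ref{tS}:} Take $t=t_c$ in Proposition \ref{pS}, so that $\rho=R$, and use \eqref{chicrit}.\qed

\bigskip
\emph{Proof of Theorem \ref{tOZ}:} The function $\hat P_t/S_t=(1-1/S_t)/t$ belongs to $L^2$. We define $Q_t$ as its inverse Fourier transform. For $t<t_c$ this is the solution of \eqref{OZ} found in \cite{LZ17}.

By \eqref{Sbounds} and the chain rule,
\begin{align}\label{inv}
|\partial^\beta(1/S_t)(k)|\lea\rho^{|\beta|}/\chi_t(\rho),\quad 0<|k|\le1.
\end{align}
For $|\beta|\ge1$ the right-hand side is at most $CR^{|\beta|-1}$, by \eqref{xi}. In particular the limit $\sigma_t:=\lim_{k\to0}1/S_t(k)$ exists, and $|1/S_t(k)-\sigma_t|\lea1/R$. Moreover $\sigma_{t_c}=0$.

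Let $\varphi$ be a smooth radial function, supported in $B(1)$ and equal to $1$ on $B(1/2)$. Put $h:=\varphi\,(1/S_t-\sigma_t)$. Then
\begin{align}\label{split}
t\hat Q_t=(1-\sigma_t)\varphi+t(1-\varphi)\hat P_t-t^2(1-\varphi)\hat P_t^2/S_t-h.
\end{align}
We claim that the inverse transforms of the first three terms are bounded and decay faster than any power. This is clear for the first term. All derivatives of the third term are integrable, because those of $\hat P_t$ lie in $L^2\cap L^\infty$ on $\{|k|\ge1/2\}$ and $S_t\ge c$. In the second term, \eqref{F2} shows that the large indices $j$ contribute a function with integrable derivatives up to any given order. Each of the finitely many other indices contributes $t(P_{t,j}-\check\varphi\ast P_{t,j})$, which is bounded and rapidly decreasing.

It remains to treat $h$. Split it smoothly into pieces $h_R$ supported where $|k|$ is comparable to $1/R$, with $R=1,2,4,\dots$. We have $|\partial^\beta h_R|\lea R^{|\beta|-1}$ for all $\beta$. Integration by parts gives
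\begin{align*}
|\check h_R(x)|\le C_\varepsilon R^{-4+\varepsilon}\min\{1,(R/|x|)^7\},
\end{align*}
and summing over $R$ proves \eqref{Qunif}. At $t=t_c$ we use \eqref{inv} directly and obtain
\begin{align*}
|\check h_R(x)|\le C_\varepsilon R^{-3+\varepsilon}\chi(R)^{-1}\min\{1,(R/|x|)^7\}.
\end{align*}
For $|x|\ge1$ we have $\chi(R)\ge\chi(|x|)\min\{1,(R/|x|)^3\}$. Hence the sum over $R$ is at most $C_\varepsilon|x|^{-3+\varepsilon}/\chi(|x|)$. By \eqref{chicrit} this proves \eqref{Qcrit}. Since $Q$ is integrable, $t_c\int Q(x)\,dx=1-\sigma_{t_c}=1$.

The continuity properties of $\hat P_t$ and the bound $S_t\ge c$ show that $t\mapsto Q_t$ is continuous in $L^2$. By \eqref{Qunif} it is also continuous in $L^1$. As $t\uparrow t_c$, the functions $P_t$ converge pointwise and boundedly to $P$. So $Q_t\ast P_t\to Q\ast P$ pointwise, and \eqref{OZ} holds almost everywhere at $t_c$. We take the version $P_t-tQ_t\ast P_t$ of $Q_t$. It is continuous off the unit sphere, so the equation and the bounds then hold everywhere.

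To prove uniqueness, let $D\in L^1$ satisfy $D+tD\ast P_t=0$. Let $\hat\psi$ be smooth with compact support in $\R^3\setminus\{0\}$. The function $\psi+t\psi\ast P_t$ has Fourier transform $\hat\psi S_t$, so it is a Schwartz function. Its convolution with $D$ vanishes, whence $\hat D\hat\psi S_t=0$. Since $S_t>0$ and $\psi$ is arbitrary, $D=0$.\qed

\begin{remark}\rm
Isotropy is essential for \eqref{mult}, and our proof says nothing about the analogous problem on $\Z^3$. The restriction to three dimensions comes from Lemma \ref{lhyper}. We expect \eqref{cross} to hold in dimensions $4$ and $5$ as well, but we do not prove this.
\end{remark}

\section{Appendix: Tilted site percolation}

Consider independent site percolation on a finite graph $G$, where the vertex $v$ is open with probability $p_v\in(0,1]$. Call $v$ {\em sure} if $p_v=1$, and {\em random} otherwise. Here $\lr$ refers to open paths. The following lemma is a site version of \cite[Proposition 1]{Feng26}, and its proof follows the one given there.

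\begin{lemma}\label{ltilt}
Let $\Sigma$, $L$ and $\{\tau\}$ be disjoint sets of sure vertices. Assume that, in every configuration, the open neighbours of any random vertex lie in at most $k_0$ clusters. Let $b$ be the number of clusters of $G-\tau$ that meet $\Sigma$ but not $L$. Then, with $k:=2^{k_0+1}+1$,
\begin{align*}
\frac{\E\big[2^b\,\I\{\tau\nlr\Sigma\}\big]}{\E\,2^b}\le\P(\tau\nlr\Sigma)^{1/k}.
\end{align*}
\end{lemma}
\emph{Proof:} Add $\tau$ to $L$, and let $b$ now count the clusters of $G$ that meet $\Sigma$ but not $L$. This does not increase $b$, and leaves it unchanged on $\{\tau\nlr\Sigma\}$. Let $\hat\P$ have density proportional to $2^b$. It suffices to prove that
\begin{align}\label{goal}
\hat\P(T\nlr\Sigma)^k\le\P(T\nlr\Sigma),\quad T\subset L.
\end{align}

Colour the clusters counted by $b$ red or blue by independent fair coins. We first show that, under $\hat\P$, the events $\{T\nlr\Sigma\}$ and $\{$a given set of vertices meets a blue cluster$\}$ are positively correlated.

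Add sure vertices $\mathsf r$ and $\mathsf b$, and join $\mathsf r$ to all of $L$. For each $u\in\Sigma$ add two vertices, each open with probability $z$, one linking $u$ to $\mathsf r$ and the other linking $u$ to $\mathsf b$. Condition on $\mathsf r\nlr\mathsf b$. As $z\uparrow1$, configurations in which both links of some $u$ are closed become negligible. Given the configuration on $G$, there are $2^b$ admissible ways of opening exactly one link at each $u$. So the limit is $\hat\P$ with its colouring, and the blue clusters are those joined to $\mathsf b$.

The event $\{T\lr\Sigma\inn G\}$ is increasing in the cluster of $\mathsf r$. Given $\mathsf r\nlr\mathsf b$, increasing functions of the clusters of $\mathsf r$ and of $\mathsf b$ are negatively correlated, by the following argument from \cite{BHK06}. Resample the two clusters alternately, each in a fresh configuration from which the other cluster and its neighbours have been deleted. This Markov chain converges to the conditional law, since all random vertices are closed with positive probability. At every stage, the cluster of $\mathsf r$ is increasing in the configurations used for $\mathsf r$ and decreasing in those used for $\mathsf b$. The reverse holds for the cluster of $\mathsf b$. So the Harris inequality applies, and letting $z\uparrow1$ proves the claim.

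We prove \eqref{goal} by induction on the number of random vertices. Adding a sure neighbour of $T$ to both $T$ and $L$ changes nothing, so we do this as long as possible. If $T$ then meets $\Sigma$, or has no further neighbour, both sides of \eqref{goal} equal $0$ or both equal $1$. Otherwise let $v$ be a random neighbour of $T$, and let $\hat\P_0$ be the tilted measure on $G-v$. Put
\begin{align*}
m&:=\hat\P_0(T\nlr\Sigma),\qquad \beta:=\hat\P_0(v\text{ is adjacent to a blue cluster}),\\
u&:=\hat\P_0(T\nlr\Sigma,\ v\text{ is adjacent to a cluster meeting }\Sigma).
\end{align*}
If $v$ is adjacent to $j$ of the clusters counted by $b$, then opening $v$ multiplies $2^b$ by $2^{-j}$. This factor is the conditional probability that none of these clusters is blue. Hence, as a function of $x=p_v$,
\begin{align*}
\hat\P(T\nlr\Sigma)=M(x):=\frac{m-xu}{1-x\beta}.
\end{align*}
The correlation inequality and $j\le k_0$ give $\beta m\le(1-2^{-k_0})u$. Therefore $(k-1)(u-\beta m)\ge2\beta m$, and on $[0,1]$,
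\begin{align*}
(M^k)''=kM^{k-2}\,\frac{(u-\beta m)\big[(k-1)(u-\beta m)-2\beta(m-xu)\big]}{(1-x\beta)^4}\ge0.
\end{align*}
So the left-hand side of \eqref{goal} is convex in $p_v$, while the right-hand side is affine. By induction \eqref{goal} holds for $p_v\in\{0,1\}$, and hence for all $p_v$.\qed

\end{document}
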